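\documentclass[a4paper,12pt]{amsart}
\usepackage{a4wide,amssymb,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\WW}{\mathcal W}
\newcommand{\VV}{\mathcal V}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\PPP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\hh}{\mathfrak h}
\newcommand{\ttt}{\mathfrak t}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
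\newtheorem*{thmintro}{Theorem}
\newtheorem*{corintro}{Corollary}
\newtheorem*{convention}{Conventions}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\title{Algebraic cycles and the variational Hodge conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Grothendieck's variational Hodge conjecture implies Kimura's finite-dimensionality conjecture for all smooth complete intersections and all projective K3 surfaces. More generally, it implies Kimura's relation on the powers of any smooth affine variety, and on the powers of any smooth projective variety modulo the hyperplane class.
\end{abstract}

\maketitle

\section{Introduction}

Kimura and O'Sullivan have conjectured that every Chow motive is {\em finite-dimensional\/} \cite{Kim}, \cite{An2}. This is known for motives of abelian type. It is also known for certain special K3 surfaces \cite{Ped}, \cite{FF}, \cite{Gu}, and a recent preprint treats surfaces with $p_g=0$ \cite{O1}. For cubic fourfolds, it is recorded as open in \cite{MR}.

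Finiteness properties of motives are known to follow from the Bloch--Beilinson conjectures together with the standard conjectures, from Voevodsky's nilpotence conjecture (cf. \cite{An2} for both), and from conservativity conjectures \cite{Ay}, \cite{Bo}. Each of these hypotheses already says something about rational equivalence. Here we ask whether finite-dimensionality follows from a hypothesis that only concerns {\em cohomology classes\/} of cycles. The closest earlier work is that of Voisin \cite{V0}, who deduced the generalized Bloch conjecture for general complete intersections from the generalized Hodge conjecture and a standard conjecture.

Our hypothesis is the following.

\begin{conjecture}[Variational Hodge conjecture \cite{Gr}]\label{vhc}
Let $f\colon\VV\to B$ be a smooth projective morphism, where $B$ is a smooth quasi-projective variety, and let $\alpha\in H^0(B,R^{2j}f_\ast\QQ)$. If $\alpha_b$ is algebraic for one $b\in B$, then $\alpha_b$ is algebraic for all $b\in B$.
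\end{conjecture}

Conjecture \ref{vhc} follows from the Hodge conjecture, and also from the Lefschetz standard conjecture \cite{An}. Our main result is that it forces a rational equivalence on the powers of an arbitrary variety. For $X$ smooth of dimension $n$, let us define the {\em Kimura cycle\/}
\[ \kappa_m(X):=\sum_{\sigma\in\Sy_m}\sgn(\sigma)^{n+1}\,\Gamma_\sigma\ \ \in A^{mn}(X^m\times X^m)\ .\]

\begin{thmintro}[=Theorem \ref{main}]
Assume Conjecture \ref{vhc}. Let $X$ be a smooth projective variety of dimension $n\ge1$, let $h\in A^1(X)$ be a very ample class, and set
\[ m:=1+(-1)^n\int_X \frac{c(T_X)}{(1+h)^2}\ .\]
Then $\kappa_m(X)$ lies in the ideal of $A^\ast(X^{2m})$ generated by the $2m$ pullbacks of $h$.
\end{thmintro}

In particular, every smooth affine variety $U$ then has $\kappa_m(U)=0$ for some $m$ (Corollary \ref{affine}). When multiplication by $h$ is sufficiently degenerate, the ideal can be dispensed with:

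\begin{corintro}[=Corollaries \ref{ci} and \ref{k3}]
Assume Conjecture \ref{vhc}. Then every smooth complete intersection in projective space, and every projective K3 surface, has finite-dimensional motive.
\end{corintro}

There is no restriction on the dimension, the degrees or the genus. Applications to Voevodsky's conjecture and to the Chow ring of powers of a K3 surface are given in Corollary \ref{other}.

These results are conditional on Conjecture \ref{vhc}, and they fall short of deducing Kimura's conjecture for {\em all\/} varieties. For a regular surface, we show that what remains to be proven is exactly the smash-nilpotence of one explicit $1$-cycle (Corollary \ref{surf}).

The proof uses a large family of cyclic covers of $X$, with an eigenspace $V$ in cohomology of some rank $r$. The line $\bigwedge^rV$ has finite monodromy, and Conjecture \ref{vhc} is applied to this line only. Together with Voisin's method of {\em spread\/}, this expresses the Kimura cycle of order $m$ as an integral over $r-m$ further copies of the cover. We then degenerate. The monodromy of $\bigwedge^rV$ turns out to be a root of unity that $r-m$ copies cannot produce, and so the integral specializes to zero.

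\begin{convention}
Varieties are irreducible and defined over $\C$. We write $A^j(X)$ for the Chow group of codimension $j$ cycles with $\QQ$-coefficients, and $A^j(X)_\C:=A^j(X)\otimes\C$. The graph of a morphism $\sigma$ is denoted $\Gamma_\sigma$. Groups act on cycles and on cohomology by pullback. The contravariant Chow motive of $X$ is denoted $\hh(X)$, and a {\em Tate motive\/} is a finite sum of twists of the motive of a point. For a family $\VV\to B$, the $k$-fold fibre product is denoted $\VV^{k/B}$. Finally, $\chi$ is the topological Euler characteristic.
\end{convention}

\section{Cyclic covers}

\begin{notation}\label{not}
Let $X$ be a smooth projective variety of dimension $n\ge1$, let $L$ be a very ample line bundle, and $h=c_1(L)$. We fix $s\in H^0(X,L)$ with smooth divisor $H$, and we write $U:=X\setminus H$. For $e\ge1$, let
\[ B_e\ \subset\ \bar B_e:=H^0(X,L^{\otimes e}) \]
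be the open set of sections $G$ whose divisor $D_G$ is smooth and transverse to $H$. For $G\in B_e$, we set
\[ r_e:=(-1)^n\chi(U\setminus D_G)=(-1)^n\int_X\frac{c(T_X)}{(1+h)(1+eh)}\ .\]
This is a polynomial in $e$ with leading term $(h^n)e^n$.
\end{notation}

\begin{definition}
Let $\ell>e$ be an odd prime, and $\zeta:=\exp(2\pi i/\ell)$. To $G\in\bar B_e$ we associate the function $g:=G/s^e$ on $U$, and the smooth affine scheme
\[ W_G:=\bigl\{(x,y)\in U\times\Gm\ \big\vert\ y^\ell=g(x)\bigr\}\ .\]
For $G\in B_e$, let $Y_G\supset W_G$ be the normalization of $X$ in $\C(W_G)$. The group $\mu_\ell$ acts on $Y_G$, with generator $y\mapsto\zeta y$. We write
\[ V^\pm_G\ \subset\ H^\ast(Y_G,\C) \]
for the $\zeta^{\pm1}$-eigenspace of this generator.
\end{definition}

The cover $Y_G\to X$ is branched along a normal crossings divisor, and so $Y_G$ has quotient singularities by Abhyankar's lemma. As $G$ varies in $B_e$, the branch divisor has relative normal crossings. Hence the $Y_G$ form a projective family $\YY\to B_e$ which is \'etale-locally a product, and the $V_G^\pm$ form local systems $V^\pm$ on $B_e$. The family of the $W_G$ will be denoted $\WW$. We keep the letters $\YY$, $\WW$ for base changes of these families.

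\begin{lemma}\label{coh}
\begin{enumerate}[(i)]
\item The spaces $V^\pm_G$ are concentrated in degree $n$, have dimension $r_e$, and are dual to one another. They inject into $H^n(W_G,\C)$.
\item The local system $\bigwedge^{r_e}V^+$ has finite monodromy.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The cover is totally ramified along $D_G$ and $H$, so $\mu_\ell$ fixes $Y_G\setminus W_G$ pointwise. Thus $H^\ast_c(W_G)\to H^\ast(Y_G)$ is an isomorphism on all non-trivial eigenspaces. By Poincar\'e duality, so is $H^\ast(Y_G)\to H^\ast(W_G)$. As $W_G$ is affine, these eigenspaces vanish outside degree $n$. Each of them is the cohomology of a rank $1$ local system on $U\setminus D_G$, which gives the dimension. Cup product gives the duality.

(ii) The determinant of a monodromy transformation of $V^+_G$ lies in $\Z[\zeta]$. Its Galois conjugates are the determinants on the other non-trivial eigenspaces. These all have absolute value $1$, since every eigenspace carries an invariant non-degenerate hermitian form. By Kronecker's theorem, the determinant is one of the finitely many roots of unity in $\QQ(\zeta)$.
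\end{proof}

We now let a cover with $e\ge2$ degenerate to a cover with $e=1$.

\begin{notation}\label{deg}
Let $e\ge2$. Given $P\in B_1$, choose $Q\in B_e$ such that $H+D_P+D_Q$ has simple normal crossings. For $t\in\Af^1$, set
\[ G_t:=Ps^{e-1}+t^{e-1}Q\ \ \in\bar B_e\ .\]
Note that $W_{G_0}=W_P$. Let $\XX\to\Af^1$ be the blow-up of $X\times\Af^1$ along $H\times0$. Its central fibre is $X_0+E$, where $X_0\cong X$ and $E$ is the exceptional divisor. Let $\wt H$ and $\wt D$ be the closures in $\XX$ of the families of divisors $H$ and $D_{G_t}$, for $t\neq0$. We view $g=G_t/s^e$ as a rational function on $\XX$.
\end{notation}

\begin{lemma}\label{snc}
There is a Zariski neighbourhood $T$ of $0\in\Af^1$ such that $G_t\in B_e$ for all $t\in T^\ast:=T\setminus0$, and such that $X_0+E+\wt H+\wt D$ has normal crossings over $T$. Moreover,
\[ \operatorname{div}(g)=\wt D-e\wt H-E\ .\]
\end{lemma}

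\begin{proof}
We trivialize $L$ locally. In the chart $t=sw$ one has $X_0=\{w=0\}$ and $E=\{s=0\}$. In the chart $s=tw'$ one has $E=\{t=0\}$ and $\wt H=\{w'=0\}$. In these charts,
\[ g=\frac{P+w^{e-1}Q}{s}=\frac{(w')^{e-1}P+Q}{t\,(w')^{e}}\ .\]
The numerators are equations for $\wt D$, whence the formula for $\operatorname{div}(g)$.

Along $w=0$ the crossings are normal because $D_P$ is smooth and transverse to $H$. Along $t=w'=0$ the same holds using $D_Q$. Consider a point of $E\cap\wt D$ with $w\neq0,\infty$. If $Q\neq0$ there, the derivative of $P+w^{e-1}Q$ with respect to $w$ is non-zero. If $Q=0$ then also $P=0$, and $dP+w^{e-1}dQ$ is non-zero on $H$ by the choice of $Q$. So the crossings are normal along the central fibre. As $\XX\to\Af^1$ is proper, it only remains to shrink the base.
\end{proof}

From now on, $\XX$ is restricted to $T$.

\begin{lemma}\label{mon}
The monodromy of $V^+_{G_t}$ around $t=0$ has determinant $\zeta^{\pm(r_e-r_1)}$.
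\end{lemma}

(The sign depends on orientation conventions, and will play no role.)

\begin{proof}
We argue as A'Campo \cite{AC}. Let $j$ be the inclusion in $\XX$ of the complement of $X_0+E+\wt H+\wt D$. On this complement, let $\LL$ be the rank $1$ local system whose fibrewise cohomology with compact support is $V^+_{G_t}$. Its monodromy around a divisor along which $g$ has order $a$ is $\zeta^{\pm a}$. By properness, $V^+_{G_t}$ with its monodromy is the cohomology of the nearby cycle complex $\Psi$ of $j_!\LL$.

At a point of $\wt H\cup\wt D$, the stalk of $\Psi$ vanishes: locally, $j_!\LL$ is an exterior product, one factor of which is an extension by zero from a punctured disc independent of $t$. At any other point of $X_0\cap E$, the Milnor fibre is homotopic to a circle on which $\LL$ has monodromy $\zeta^{\pm1}$, and so the stalk vanishes as well.

What is left of the central fibre is the disjoint union of $U\setminus D_P$ and an open $E^\circ\subset E$. On both pieces, $\Psi$ is a rank $1$ local system. The monodromy around $t=0$ acts trivially on the first piece, and as the scalar $\zeta^{\pm1}$ on the second. Hence the determinant is $\zeta^{\pm\chi(E^\circ)}$. Taking Euler characteristics gives $r_e=r_1+(-1)^n\chi(E^\circ)$.
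\end{proof}

We will need a model for the fibre powers of $\XX$. The construction is standard (cf. \cite{GS} for curves).

\begin{lemma}\label{model}
For any $k\ge1$, there is a smooth variety $\PPP$ with a projective morphism $\PPP\to\XX^{k/T}$, which is an isomorphism over $T^\ast$, such that:
\begin{enumerate}[(i)]
\item the central fibre $\PPP_0$ is reduced, and its sum with the $k$ pullbacks of $\wt H+\wt D$ has normal crossings;
\item the pullbacks $g_1,\ldots,g_k$ of $g$ have order $0$ or $-1$ along each component of $\PPP_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u,v$ be local equations of $X_0,E$ with $t=uv$, and let $u_i,v_i$ be their pullbacks from the $i$th factor. We define $\PPP$ by blowing up the product of the ideals $(u_i,u_j)$, $i<j$.

Consider a point of the central fibre of $\XX^{k/T}$. If its $i$th coordinate is not in $X_0\cap E$, then the $i$th factor is smooth over $T$, and $\wt H+\wt D$ has relative normal crossings there. Moreover $u_i$ is $1$ or $t$ up to a unit, so that the ideals $(u_i,u_j)$ are principal. These factors may therefore be ignored.

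Each remaining factor is \'etale-locally $\Af^2_{u,v}\times\Af^{n-1}$, where $\wt H$ is absent and $\wt D$ (if present) is a coordinate hyperplane in $\Af^{n-1}$. We are thus blowing up $\{u_1v_1=\cdots=u_av_a\}$. In each local ring of the blow-up the $u_i$ are totally ordered by divisibility. So, up to permuting the indices, the blow-up is covered by the affine space with coordinates
\[ u_1,\ u_2/u_1,\ \ldots,\ u_a/u_{a-1},\ v_a\ .\]
The product of these coordinates is $t$, which proves (i).

By (i), the pullbacks of $\wt H$ and $\wt D$ contain no component of $\PPP_0$. Since $v_i$ divides $t$, it has order $0$ or $1$ along each component. Now (ii) follows from the formula for $\operatorname{div}(g)$.
\end{proof}

\section{Some general preliminaries}

\subsection{Quotient singularities}

\begin{theorem}[Vistoli \cite{Vis}]\label{vis}
The Chow groups with rational coefficients of varieties with quotient singularities have an intersection product and pullbacks along arbitrary morphisms, satisfying the projection formula.
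\end{theorem}

\begin{proof}
Such a variety is the moduli space of a smooth Deligne--Mumford stack, and so its rational Chow groups agree with its operational Chow groups \cite[Sections 2 and 6]{Vis}.
\end{proof}

These operations are compatible with the cycle class map, as in the smooth case.

\subsection{Specialization}

The next lemma is well-known. We include the proof because our fibres are not proper.

\begin{lemma}\label{spec}
Let $\VV\to B$ be a smooth morphism to a smooth variety, and let $\gamma\in A^j(\VV)_\C$.
\begin{enumerate}[(i)]
\item If $\gamma$ restricts to zero on the very general fibre, then $\gamma$ vanishes over a dense open of $B$.
\item If $B$ is a curve and $\gamma$ vanishes over a dense open of $B$, then $\gamma$ restricts to zero on every fibre.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The family and the components of $\gamma$ are defined over a countable algebraically closed field $F\subset\C$. A very general fibre is obtained from the generic fibre of the model over $F$ by a field extension. Field extensions are injective on rational Chow groups, so $\gamma$ vanishes on the generic fibre.

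(ii) The class $\gamma$ is supported on finitely many fibres, and fibres have trivial normal bundle.
\end{proof}

\subsection{Finite-dimensional motives}

\begin{definition}[Kimura \cite{Kim}]
A Chow motive $M$ is {\em even\/} if $\bigwedge^mM=0$ for some $m$, and {\em odd\/} if $\Sym^mM=0$ for some $m$. It is {\em finite-dimensional\/} if it is the sum of an even and an odd motive. A morphism $f$ is {\em smash-nilpotent\/} if $f^{\otimes N}=0$ for some $N$.
\end{definition}

If $M=(X,\pi)$ with $\dim X=n$, then $\frac1{m!}\,\pi^{\otimes m}\circ\kappa_m(X)\circ\pi^{\otimes m}$ is the projector defining $\bigwedge^mM$ for $n$ even, and $\Sym^mM$ for $n$ odd.

\begin{theorem}[Kimura, Voevodsky, Voisin]\label{kim}
\begin{enumerate}[(i)]
\item The smash-nilpotent morphisms form a tensor ideal, and a smash-nilpotent endomorphism is nilpotent.
\item Algebraically trivial cycles are smash-nilpotent. So are morphisms between an even and an odd motive.
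\item A summand of a finite-dimensional motive is finite-dimensional. A numerically trivial endomorphism of a finite-dimensional motive is nilpotent. A finite-dimensional motive without odd cohomology is even.
\item For any smooth projective curve $C$, the motive $\hh^1(C)$ is odd.
\end{enumerate}
\end{theorem}

\begin{proof}
The statement on algebraically trivial cycles is due to Voevodsky \cite{Voe} and Voisin \cite{V94}. For the rest, see \cite{Kim} and \cite{An2}.
\end{proof}

\subsection{Spread for cyclic covers}

The following is an instance of Voisin's method \cite{V0}, in the stratified form used in \cite{FLV}. We say that a cycle on $\WW^{2m/B_e}$ (or on one of its fibres) is {\em balanced\/} if the generators of the first $m$ copies of $\mu_\ell$ act on it as $\zeta$, and those of the last $m$ copies as $\zeta^{-1}$. We write $\gamma\mapsto\gamma^{\rm bal}$ for the projector on this eigenspace.

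\begin{proposition}\label{spread}
Assume $e\ge2m$. The balanced part of $A^{mn}(\WW^{2m/B_e})_\C$ is spanned by the classes $\Gamma_\sigma^{\rm bal}$, where $\sigma\in\Sy_m$ acts on $\WW^{m/B_e}$ by permutation.
\end{proposition}

\begin{proof}
It suffices to prove this over $\bar B_e$. A point of $\WW^{2m/\bar B_e}$ consists of a section $G$ and pairs $(x_i,y_i)$, $1\le i\le 2m$. We stratify according to the partition of $\{1,\ldots,2m\}$ that records which of the $x_i$ coincide. A stratum with $a$ blocks has codimension $(2m-a)n$. Its components are obtained by fixing the ratios $y_i/y_j\in\mu_\ell$ within each block.

Let $U^{[a]}_\circ\subset U^a$ be the complement of the diagonals. As $a\le e+1$, any $a$ distinct points impose independent conditions on $\bar B_e$. Forgetting $G$ therefore makes each component an affine bundle over $U^{[a]}_\circ\times\Gm^a$. It follows that its Chow groups are generated by pullbacks from $U^{[a]}_\circ$.

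If some block is a singleton, the corresponding copy of $\mu_\ell$ preserves each component and fixes these pullbacks. Such a stratum carries no balanced class. If no block is a singleton, then $a\le m$. The stratum then contributes to codimension $mn$ only when all blocks are pairs, and only through the fundamental classes of its components. For each pair, the diagonal copy of $\mu_\ell$ fixes these classes. Since $\zeta^{\pm2}\neq1$, a balanced class can only occur if every pair joins one of the first $m$ indices to one of the last $m$.

In that case, the closures of the components are the translates under $\mu_\ell^{2m}$ of some $\Gamma_\sigma$. One concludes with the localization sequence, as taking the balanced part is exact.
\end{proof}

\section{Main results}

Throughout this section we assume Conjecture \ref{vhc}. In the set-up of Notation \ref{not}, we make the following choices, in this order:
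\begin{equation}\label{choice}
m:=r_1+1\ ;\qquad e\ge2m\ \hbox{ such that }\ r:=r_e>m\ ;\qquad \ell>\max(e,2r)\ \hbox{ prime}\ .
\end{equation}
We write $B:=B_e$ and $k:=r-m$. The inequality that drives the proof is
\begin{equation}\label{ineq} k<r-r_1\ .\end{equation}

\subsection{The determinant cycle}

By Lemma \ref{coh}(ii), the kernel of the monodromy character of $\bigwedge^rV^+$ defines a finite \'etale Galois cover $B'\to B$, say with group $\Theta$. Over $B'$, we choose flat generators
\[ \lambda^\pm_b\ \in\ \textstyle\bigwedge^rV^\pm_b\ \subset\ (V_b^\pm)^{\otimes r}\ \subset\ H^{rn}(Y_b^r,\C)\ .\]
The sections $\lambda^\pm$ are eigenvectors for $(\mu_\ell^r\rtimes\Sy_r)\times\Theta$. The generator of each copy of $\mu_\ell$ acts as $\zeta^{\pm1}$, the group $\Sy_r$ acts through $\sgn^{n+1}$, and $\Theta$ acts on $\lambda^+$ and $\lambda^-$ through inverse characters. We fix a general point $o\in B'$, and write $R:=Y_o^r$.

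\begin{proposition}\label{det}
There exist cycles
\[ \omega^\pm\ \in\ A^{rn}\bigl(R\times\YY^{r/B'}\bigr)_\C \]
whose restriction to the fibre over any $b\in B'$ has cohomology class $\lambda_o^\mp\otimes\lambda_b^\pm$. They can be chosen to be eigenvectors for $(\mu_\ell^r\rtimes\Sy_r)\times\Theta$ (acting trivially on $R$), with the same characters as $\lambda^\pm$.
\end{proposition}

\begin{proof}
The line $\bigwedge^rV^\pm_o$ is a full eigenspace for the action of $\mu_\ell^r\rtimes\Sy_r$ on $H^\ast(R,\C)$. The projector on this line is thus a linear combination of graphs. Its class is a non-zero multiple of $\lambda^\mp_o\otimes\lambda^\pm_o$.

So the flat section $b\mapsto\lambda_o^\mp\otimes\lambda_b^\pm$ is algebraic at $b=o$. The monodromy invariant classes and the algebraic classes are both $\QQ$-subspaces of $H^{2rn}(R\times R,\QQ)$. Hence our section is a $\C$-linear combination of rational flat sections $\alpha$ that are algebraic at $o$.

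Take a projective resolution of singularities of $\YY$. Over a dense open of $B'$ it is a smooth family resolving the fibres, and $o$ lies in this open since it is general. We pull back $\alpha$ to the corresponding resolution of $R\times\YY^{r/B'}$, apply Conjecture \ref{vhc}, and push forward. This shows that $\alpha_b$ is algebraic for general $b$.

The cycles representing the $\alpha_b$ are parametrized by countably many products of relative Hilbert schemes, so one component dominates $B'$ (cf. \cite{V0}). We cut it down to a generically finite cover of $B'$, push forward the closure of the universal cycle, and divide by the degree. This gives a cycle on $R\times\YY^{r/B'}$ with class $\alpha_b$ on the general fibre, and hence on every fibre. Finally, we take the appropriate linear combination and project to the required eigenspace.
\end{proof}

Let us write $\YY^{r/B'}=\YY^{m/B'}\times_{B'}\YY^{k/B'}$, and restrict the first $m$ factors to $\WW\subset\YY$. On
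\[ R\times\bigl(\WW^{m/B'}\times_{B'}\YY^{k/B'}\times_{B'}\WW^{m/B'}\bigr) \]
we pull back $\omega^+$ using the first copy of $\WW^{m/B'}$, and $\omega^-$ using the second copy. The projection ${\rm pr}$ that forgets $R$ and $\YY^{k/B'}$ is proper, so we can define
\begin{equation}\label{gamma}
\gamma:={\rm pr}_\ast(\omega^+\cdot\omega^-)\ \ \in\ A^{mn}\bigl(\WW^{2m/B'}\bigr)_\C\ .
\end{equation}
Let $\kappa:=\sum_\sigma\sgn(\sigma)^{n+1}\Gamma_\sigma$ denote the relative Kimura cycle on $\WW^{2m/B'}$. We use the same letter over any other base.

\begin{proposition}\label{integral}
There exists $c\in\C^\ast$ such that $\gamma=c\,\kappa^{\rm bal}$ in $A^{mn}(\WW^{2m/B'})_\C$.
\end{proposition}

\begin{proof}
The cycle $\gamma$ is $\Theta$-invariant, so it is the pullback of a cycle over $B$. It is balanced, and the group $\Sy_m$ permuting the first $m$ factors acts on it through $\sgn^{n+1}$. By Proposition \ref{spread}, it is a multiple of $\kappa^{\rm bal}$.

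Up to the non-zero factor $\pm\int_R\lambda_o^-\lambda_o^+$, the class of $\gamma$ on a fibre is the contraction of $\lambda_b^+$ and $\lambda_b^-$ along their last $k$ factors. This is a non-zero multiple of the identity tensor in $\bigwedge^mV_b^+\otimes\bigwedge^mV_b^-$. It is non-zero in $H^\ast(W_b^{2m},\C)$ by Lemma \ref{coh}(i), since $m\le r$. Hence $c\neq0$.
\end{proof}

\subsection{A vanishing in the limit}

\begin{proposition}\label{limit}
For every $P\in B_1$, one has
\[ \kappa_m(W_P)^{\rm bal}=0\ \ \hbox{in}\ A^{mn}(W_P^{2m})_\C\ .\]
\end{proposition}

\begin{proof}
We specialize the equality of Proposition \ref{integral} along the curve $T^\ast\to B$, $t\mapsto G_t$, of Notation \ref{deg} and Lemma \ref{snc}.

\smallskip
\noindent{\em Step 1: the base change.} Let $T'$ be the normalization of $T$ in the field obtained by adjoining $\tau=t^{1/\ell}$ to the function field of a component of $T^\ast\times_BB'$. The cover $T'\to T$ is Galois, and \'etale over $T^\ast$. We choose a point $0'$ above $0$, remove the other points above $0$, and write $T'^\ast:=T'\setminus0'$.

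By Lemma \ref{mon}, the local monodromy of $T^\ast\times_BB'$ at $0$ has order dividing $\ell$. Hence $\tau$ is a uniformizer at $0'$, and the stabilizer of $0'$ is generated by an automorphism $\iota$ with $\iota^\ast\tau=\zeta\tau$. The morphism $T'^\ast\to B'$ intertwines $\iota$ with the element of $\Theta$ given by a simple loop around $0$.

We pull back $\omega^\pm$, $\gamma$ and the equality of Proposition \ref{integral} to $T'^\ast$. Lemma \ref{mon} and Proposition \ref{det} give
\begin{equation}\label{eigen}
\iota^\ast\omega^+=\zeta^{a}\,\omega^+\ ,\qquad a=\pm(r-r_1)\ .
\end{equation}

\smallskip
\noindent{\em Step 2: the models.} The family $\WW$ extends to the smooth family
\[ \WW=\bigl\{y^\ell=G_t(x)/s(x)^e\bigr\}\ \subset\ U\times\Gm\times T'\ ,\]
with central fibre $W_P$. The automorphism $\iota$ acts on it through $T'$, and fixes $W_P$ pointwise.

Let $\PPP$ be as in Lemma \ref{model}, and let $\ZZ$ be the normalization of $\PPP\times_TT'$ in the function field of $\YY^{k/T'^\ast}$. This field is obtained by adjoining $y_1,\ldots,y_k$ with $y_i^\ell=g_i$. The variety $\ZZ$ is projective over $T'$, and coincides with $\YY^{k/T'^\ast}$ over $T'^\ast$. It is an open subset of a normal finite cover of $\PPP$ branched along a normal crossings divisor, and so it has quotient singularities. The group $\langle\iota\rangle\times\mu_\ell^k$ acts on $\ZZ$.

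We extend $\omega^\pm$ to cycles
\[ \bar\omega^\pm\ \in\ A^{rn}\bigl(R\times(\WW^{m/T'}\times_{T'}\ZZ)\bigr)_\C\ .\]
After averaging, these are eigenvectors for $\langle\iota\rangle\times\mu_\ell^k$ with the same characters as $\omega^\pm$. The products of $\ZZ$ with $R$ and with copies of $\WW$ again have quotient singularities, because $\WW\to T'$ is smooth. So by Theorem \ref{vis}, formula (\ref{gamma}) defines an extension
\[ \bar\gamma:={\rm pr}_\ast(\bar\omega^+\cdot\bar\omega^-)\ \in\ A^{mn}\bigl(\WW^{2m/T'}\bigr)_\C \]
of $\gamma$. By Proposition \ref{integral} and Lemma \ref{spec}(ii), its restriction to the central fibre is
\begin{equation}\label{central}
\bar\gamma\vert_{0'}=c\,\kappa_m(W_P)^{\rm bal}\ .
\end{equation}

\smallskip
\noindent{\em Step 3: the inertia groups.} Let $F$ be a component of the central fibre of $\ZZ$, lying over the component $F_0$ of $\PPP_0$. Let $I\subset\{1,\ldots,k\}$ be the set of $i$ such that $g_i$ has order $-1$ along $F_0$. Set $z_i:=\tau y_i$ for $i\in I$, and $z_i:=y_i$ otherwise.

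Near the generic point of $F_0$, the morphism $\PPP\to T$ is smooth and the $z_i^\ell$ are units on $\PPP$ (Lemma \ref{model}). There, $\ZZ$ is the \'etale cover of $\PPP\times_TT'$ obtained by adjoining the $z_i$. Let $\theta\in\langle\iota\rangle\times\mu_\ell^k$ be the element that acts as $\iota$ on $T'$, multiplies $y_i$ by $\zeta^{-1}$ for $i\in I$, and fixes the other $y_i$. Then $\theta$ fixes all $z_i$, and acts trivially on the central fibre of $\PPP\times_TT'$. Hence $\theta$ is the identity on a dense open of $F$, and so on all of $F$.

Let $\wt F\to F$ be a resolution of singularities, and consider
\[ \nu_F\colon\ \ R\times W_P^m\times\wt F\ \to\ R\times\bigl(\WW^{m/T'}\times_{T'}\ZZ\bigr)\ .\]
We have just seen that $\theta\circ\nu_F=\nu_F$. Using (\ref{eigen}), we get
\[ \nu_F^\ast\bar\omega^+=\nu_F^\ast\theta^\ast\bar\omega^+=\zeta^{\,a-\vert I\vert}\,\nu_F^\ast\bar\omega^+\ .\]
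But (\ref{ineq}) gives $\vert I\vert\le k<\vert a\vert\le r$. The integer $a-\vert I\vert$ is therefore non-zero, and of absolute value less than $2r<\ell$. It follows that
\begin{equation}\label{zero} \nu_F^\ast\bar\omega^+=0\ .\end{equation}

\smallskip
\noindent{\em Step 4: conclusion.} Intersecting with the Cartier divisor lying over $0'$ commutes with proper pushforward. By the projection formula, $\bar\gamma\vert_{0'}$ is thus a sum, over the components $F$, of the pushforwards of $\nu_F^\ast\bar\omega^+\cdot\nu_F^\ast\bar\omega^-$ along
\[ R\times W_P^m\times\wt F\times W_P^m\ \to\ W_P^{2m}\ .\]
Each term vanishes by (\ref{zero}). In view of (\ref{central}) and $c\neq0$, the proposition is proven.
\end{proof}

\subsection{Kimura's relation}

\begin{theorem}\label{main}
Assume Conjecture \ref{vhc}. Let $X$ be a smooth projective variety of dimension $n\ge1$, let $h\in A^1(X)$ be a very ample class, and set $m:=1+(-1)^n\int_Xc(T_X)/(1+h)^2$. There exist $\gamma_i\in A^{mn-1}(X^{2m})$ such that
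\[ \kappa_m(X)=\sum_{i=1}^{2m}h_i\cdot\gamma_i\ \ \hbox{in}\ A^{mn}(X^{2m})\ .\]
(Here $h_i$ is the pullback of $h$ from the $i$th factor.)
\end{theorem}

\begin{proof}
The integer $m$ is $r_1+1$, as in (\ref{choice}). It does not depend on the choice of the smooth hyperplane section $H$.

First we get rid of the cover. Fix $P\in B_1$. The schemes $W_{s+uP}$ form a smooth family over $u\in\Af^1$, and $s+uP\in B_1$ for all but finitely many $u$. By Proposition \ref{limit} and Lemma \ref{spec}, the cycle $\kappa^{\rm bal}$ also vanishes on the fibre $W_s^{2m}$ over $u=0$. Now $W_s=U\times\mu_\ell$, and the restriction of $\kappa^{\rm bal}$ to the component $(U\times\{1\})^{2m}$ is $\ell^{-m}\kappa_m(U)$. Hence
\begin{equation}\label{open}
\kappa_m(X\setminus H)=0\ \ \hbox{in}\ A^{mn}\bigl((X\setminus H)^{2m}\bigr)
\end{equation}
for every smooth $H\in\Pi:=\vert L\vert$.

Next we let $H$ move. Let $\HH_i\subset X^{2m}\times\Pi$ be the divisor where the $i$th point lies on the hyperplane section. Its class is $h_i+\eta$, where $\eta$ is the hyperplane class of $\Pi$. By (\ref{open}), Lemma \ref{spec}(i) and localization, there are cycles $\beta_i$ on $\HH_i$ such that $\kappa_m(X)\times\Pi$ agrees with the sum of the pushforwards of the $\beta_i$ over a dense open $\Pi^\circ\subset\Pi$.

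Since $\HH_i$ is a projective bundle over $X^{2m}$, the cycle $\beta_i$ is the restriction of a class $\sum_a\gamma_{i,a}\,\eta^a$ with $\gamma_{i,a}\in A^\ast(X^{2m})$. Its pushforward is then $(h_i+\eta)\sum_a\gamma_{i,a}\,\eta^a$. Restricting to a point of $\Pi^\circ$, we obtain the theorem with $\gamma_i:=\gamma_{i,0}$.
\end{proof}

\begin{remark}
Conjecture \ref{vhc} was used only in Proposition \ref{det}. For a given $X$, the conclusion of Theorem \ref{main} therefore holds as soon as the classes $\lambda_o^\mp\otimes\lambda_b^\pm$ are algebraic, for one choice of $(e,\ell)$ as in (\ref{choice}), and for very general $H$ and $b$.
\end{remark}

\section{Corollaries}

\subsection{Affine varieties}

\begin{corollary}\label{affine}
Assume Conjecture \ref{vhc}. For every smooth affine variety $U$, there exists $m$ such that $\kappa_m(U)=0$.
\end{corollary}

\begin{proof}
We may assume $\dim U\ge1$. Take the projective closure of $U\subset\Af^N$, and resolve its singularities by blowing up centres in the boundary. The resulting compactification $X$ has a very ample class $h$ that is a combination of boundary divisors. Then $h\vert_U=0$, and one restricts the equality of Theorem \ref{main} to $U^{2m}$.
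\end{proof}

\subsection{Complete intersections}

Let $L_h\colon\hh(X)\to\hh(X)(1)$ denote multiplication by $h$. As a correspondence, each term $h_i\cdot\gamma_i$ in Theorem \ref{main} is the composition of $\gamma_i$, on the left or on the right, with $L_h$ acting on one factor of $X^m$.

\begin{corollary}\label{ci}
Assume Conjecture \ref{vhc}. Every smooth complete intersection $X\subset\PP^N$ has finite-dimensional motive. More precisely, its primitive motive is even if $\dim X$ is even, and odd if $\dim X$ is odd.
\end{corollary}

\begin{proof}
Let $X$ have dimension $n\ge1$ and multidegree $(d_1,\ldots,d_c)$, and let $\iota\colon X\to\PP^N$ be the inclusion. The primitive motive is defined by the symmetric projector
\[ \pi:=\Delta_X-\frac1{\deg X}\sum_{a=0}^nh^a\times h^{n-a}\ .\]
Its complement is a Tate motive, and $\pi\circ\iota^\ast=0$.

We use the Cayley trick. Let $q\colon\PP\to\PP^N$ be the bundle of rank $1$ quotients of $\bigoplus_a\OO(d_a)$. The equations of $X$ define a smooth divisor $j\colon Z\hookrightarrow\PP$ in the very ample linear system $\vert\OO_\PP(1)\vert$. It has dimension $n+2(c-1)$, and contains the $\PP^{c-1}$-bundle $p\colon q^{-1}(X)\to X$. Let $i\colon q^{-1}(X)\to Z$ be the inclusion, and consider
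\[ \Phi:=p_\ast i^\ast\colon\ \ \hh(Z)\ \to\ \hh(X)(1-c)\ .\]
The normal bundle of $i$ restricts to $\Omega^1_{\PP^{c-1}}(1)$ on the fibres of $p$, and so $\Phi\circ{}^t\Phi=(-1)^{c-1}\Delta_X$.

Let $\xi\in A^1(Z)$ be the class of $\OO_\PP(1)$. Then $L_\xi=j^\ast j_\ast$, and $\Phi\circ j^\ast=\iota^\ast q_\ast$ by base change. Hence
\[ \pi\circ\Phi\circ L_\xi=0\ ,\qquad L_\xi\circ{}^t\Phi\circ\pi=0\ ,\]
the second equality being the transpose of the first. We apply Theorem \ref{main} to $(Z,\xi)$, and compose with $(\pi\circ\Phi)^{\otimes m}$ on the left and $({}^t\Phi\circ\pi)^{\otimes m}$ on the right. As $\dim Z\equiv n\bmod 2$, this gives
\[ \pi^{\otimes m}\circ\kappa_m(X)\circ\pi^{\otimes m}=0\ .\qedhere\]
\end{proof}

\subsection{Surfaces}

Let $S$ be a smooth projective surface with $H^1(S,\OO_S)=0$. Choose a point $x\in S$, and dual bases $D_a$, $D_a^\vee$ of $A^1(S)$. The transcendental motive $\ttt^2(S)$ of \cite{KMP} is defined by the symmetric projector
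\[ \pi:=\Delta_S-x\times S-S\times x-\sum_aD_a\times D_a^\vee\ .\]
Its complement in $\hh(S)$ is a Tate motive.

\begin{corollary}\label{surf}
Assume Conjecture \ref{vhc}. Let $S$ be a surface as above, and let $h\in A^1(S)$ be very ample. The following are equivalent:
\begin{enumerate}[(i)]
\item $S$ has finite-dimensional motive;
\item the $1$-cycle $\pi\circ L_h\circ\pi\in A^3(S\times S)$ is smash-nilpotent.
\end{enumerate}
They hold if $h$ is a $\QQ$-linear combination of classes of rational curves.
\end{corollary}

\begin{proof}
A morphism in either direction between $\ttt^2(S)$ and a Tate motive is given by elements of $\pi_\ast A^\ast(S)$. These are $0$-cycles of degree $0$, so such a morphism is smash-nilpotent by Theorem \ref{kim}(ii).

Assume (ii). By the above, $\pi\circ L_h$ and $L_h\circ\pi$ are smash-nilpotent as well. Theorem \ref{main} then shows that the projector defining $\bigwedge^m\ttt^2(S)$ is smash-nilpotent. It is therefore zero, by Theorem \ref{kim}(i).

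Assume (i), so that $\ttt^2(S)$ is even. The morphism $L_h$ factors over $\hh(C)$, where $C$ is a smooth hyperplane section. As $\hh(C)$ is the sum of a Tate motive and an odd motive, any morphism $\ttt^2(S)\to\hh(C)$ is smash-nilpotent. This gives (ii).

Finally, if $h$ is a combination of rational curves, then $L_h$ factors over a sum of copies of the Tate motive $\hh(\PP^1)$, and so (ii) holds.
\end{proof}

\begin{corollary}\label{k3}
Assume Conjecture \ref{vhc}. Every projective K3 surface has finite-dimensional motive.
\end{corollary}

\begin{proof}
By the theorem of Bogomolov and Mumford \cite[Appendix]{MM}, an ample divisor on a K3 surface is linearly equivalent to a sum of rational curves. So Corollary \ref{surf} applies.
\end{proof}

\begin{remark}
We have not been able to deduce condition (ii) of Corollary \ref{surf} from Conjecture \ref{vhc} for an arbitrary regular surface. The cycle in question is homologically trivial, so (ii) is a case of Voevodsky's conjecture \cite{Voe}.
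\end{remark}

\subsection{Smash-nilpotence, hyperk\"ahler varieties}

\begin{corollary}\label{other}
Assume Conjecture \ref{vhc}.
\begin{enumerate}[(i)]
\item On a smooth complete intersection or a projective K3 surface, every numerically trivial self-correspondence of degree $0$ is nilpotent.
\item On a smooth complete intersection of odd dimension, every numerically trivial cycle is smash-nilpotent. This applies in particular to the difference of two lines on a quintic threefold.
\item For any projective K3 surface $S$ and any $N$, the subalgebra of $A^\ast(S^N)$ generated by divisors and pullbacks of the diagonal injects into cohomology.
\item The Fano variety of lines on a smooth cubic hypersurface has finite-dimensional motive. So does every smooth projective moduli space of stable sheaves on a K3 surface.
\end{enumerate}
\end{corollary}

\begin{proof}
Statement (i) follows from Corollaries \ref{ci} and \ref{k3}, by Theorem \ref{kim}(iii).

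For (ii), a numerically trivial cycle is fixed by the projector $\pi$ in the proof of Corollary \ref{ci}. It thus defines a morphism from a Tate motive to the primitive motive, which is odd. One concludes with Theorem \ref{kim}(ii).

Yin \cite{Yin} has shown that (iii), which was conjectured by Voisin, is equivalent to the finite-dimensionality of $\hh(S)$.

As for (iv), the Fano variety of lines has finite-dimensional motive whenever the cubic does \cite{La}. The motive of the moduli space is a summand of a finite sum of twisted motives of powers of the K3 surface \cite{Bul}.
\end{proof}

\end{document}
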